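\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ao}{\mathring{A}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\begin{document}
\title[The generalized Willmore conjecture]{The generalized Willmore conjecture in and around the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 3$ we find the least value of the conformal Willmore energy $\int|\Ao|^n$ among closed embedded hypersurfaces of $\Sp^{n+1}$ with homology in the middle degree. The minimizers are the conformal images of one product of spheres. For large $n$ we prove the corresponding result in every degree between $2n/5$ and $3n/5$. This confirms a conjecture of Guo, Li and Wang from 2001 in these cases and extends the Willmore inequality of Marques and Neves to higher dimensions. In all remaining cases we obtain the conjectured bound up to a factor $0.93$.
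\end{abstract}

\maketitle

\section{Introduction}

\noindent The Willmore problem asks how much a closed hypersurface has to bend in order to carry a given topology. For tori in $\Sp^3$ the answer is $\int(1+H^2)\geq 2\pi^2$. Ros \cite{Ro} obtained this inequality for antipodally symmetric tori from the isoperimetric problem in $\mathbb{RP}^3$, and Marques and Neves \cite{MN} proved it in general.

Viana \cite{V} carried the theorem of Ros to all dimensions. Consider the minimal Clifford hypersurfaces
\[
C_{k,l}=\Sp^k\big(\sqrt{k/n}\big)\times\Sp^l\big(\sqrt{l/n}\big)\subset\Sp^{n+1},\qquad k+l=n,
\]
and let $\sigma_n=|C_{\lfloor n/2\rfloor,\lceil n/2\rceil}|$ be the least of their areas. He showed that $\int_\Sigma(1+H^2)^{n/2}\geq\sigma_n$ when both sides of $\Sigma$ are antipodally invariant. For minimal hypersurfaces the symmetry has recently been removed in \cite{OAI}, which settles the Solomon--Yau conjecture.

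We are interested in hypersurfaces that are neither symmetric nor minimal. When $n\geq3$ the integral above is no longer a conformal invariant. The standard invariant extension of the Willmore energy is
\[
\W(\Sigma)=\int_\Sigma|\Ao|^n\,d\Sigma,
\]
where $\Ao$ is the trace-free second fundamental form. Guo, Li and Wang showed that the \textit{Willmore tori}
\[
T_{k,l}=\Sp^k\big(\sqrt{l/n}\big)\times\Sp^l\big(\sqrt{k/n}\big)
\]
are stable critical points of $\W$, and they proposed the following generalization of the Willmore conjecture.

\begin{conjecture}[Guo, Li and Wang \cite{GLW}]\label{conj}
If $\Sigma\subset\Sp^{n+1}$ is embedded and diffeomorphic to $\Sp^k\times\Sp^l$, then $\W(\Sigma)\geq\W(T_{k,l})$, with equality only for conformal images of $T_{k,l}$.
\end{conjecture}

Our main result needs only a homological assumption. Throughout, homology has coefficients in an arbitrary fixed field, $1\leq k\leq n-1$ and $l=n-k$.

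\begin{theorem}\label{main}
There is an integer $n_0$ with the following property. Suppose that
\begin{enumerate}
\item[(a)] $n\geq3$ and $|k-l|\leq1$, or
\item[(b)] $n\geq n_0$ and $2n/5\leq k\leq 3n/5$.
\end{enumerate}
If $\Sigma\subset\Sp^{n+1}$ is a closed connected embedded hypersurface with $H_k(\Sigma)\neq0$, then
\[
\int_\Sigma|\Ao|^n\,d\Sigma\ \geq\ k^{l/2}\,l^{k/2}\,|\Sp^k|\,|\Sp^l|=\W(T_{k,l}).
\]
Equality holds if and only if $\Sigma$ is a conformal image of $T_{k,l}$.
\end{theorem}

\begin{corollary}
Conjecture \ref{conj} holds for all the products $\Sp^k\times\Sp^k$ and $\Sp^k\times\Sp^{k+1}$, and for all but finitely many of the products $\Sp^k\times\Sp^l$ with $2/3\leq k/l\leq3/2$.
\end{corollary}

\noindent The case $\Sp^1\times\Sp^1$ is the theorem of Marques and Neves. By stereographic projection the same statements hold in $\R^{n+1}$.

Here is what was known about $\W$ for $n\geq3$. The Morse theoretic method of Chern and Lashof \cite{CL} bounds it from below in terms of Betti numbers; see Shiohama and Xu \cite{SX} and Onti and Vlachos \cite{OV}. That method does not reach the sharp constant. For tori in $\Sp^3$ it gives $4\pi$ in place of $2\pi^2$. H. Li \cite{Li} characterized the $T_{k,l}$ among the critical points of $\W$ by a pinching condition.

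The proof starts from one construction. The arguments in \cite{Ro,MN,V} use the distance function to $\Sigma$, whose level sets are controlled by the mean curvature. We replace the distance by a min-max value. If $\Omega$ is a side of $\Sigma$ with $H_k(\Omega)\neq0$, we let $f(x)$ be the least radius of a ball about $x$ that contains a nontrivial $k$-cycle of $\Omega$. Functions of this kind are the min-max selectors of Chaperon \cite{Cha} and Viterbo \cite{Vit}. The level sets of $f$ lie on the part of the wave front of $\Sigma$ that has passed exactly $k$ focal points. There the Jacobian is bounded by
\[
D_k(A)=\max_{\lambda_{k+1}\leq s\leq\lambda_k}|\det(A-s)|,
\]
where $\lambda_1\geq\dots\geq\lambda_n$ are the principal curvatures. The measure $D_k(A)\,d\Sigma$ is conformally invariant. Moreover, $f$ tends to the distance from a point as the conformal images of $\Sigma$ degenerate. The level sets therefore close up to a sweepout with $n+3$ parameters, and the blow-up analysis of \cite{MN} is not needed. This gives an inequality in every degree.

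\begin{theorem}\label{general}
If $\Sigma\subset\Sp^{n+1}$, $n\geq2$, is a closed connected embedded hypersurface with $H_k(\Sigma)\neq0$, then
\[
\int_\Sigma D_k(A)\,d\Sigma\geq\sigma_n
\]
for one of the two choices of unit normal. In particular, $\W(\Sigma)>0.93\,\W(T_{k,l})$.
\end{theorem}

Part (a) of Theorem \ref{main} follows from this. A sweepout only detects the smallest Clifford hypersurface, so part (b) requires another argument. We balance a function of $f$ by the conformal group, in the manner of Hersch \cite{He} and Li and Yau \cite{LY}, and compare it with the spherical harmonics of degree two. The critical points of index $k$ that are not selected by $f$ produce an error term. We cancel it against critical points of index $k\pm1$.

\begin{remark}
Theorem \ref{general} and part (a) use the value of the $(n+3)$-width of the sphere, which comes from the preprints \cite{OAI,Che} and is quoted as Theorem \ref{width}. Part (b) uses neither these preprints nor minimal hypersurfaces. We do not compute $n_0$, and we do not prove Conjecture \ref{conj} outside the ranges (a) and (b).
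\end{remark}

\section{Willmore tori}\label{tori}

We use the convention $A=-\overline\nabla N$. Let $r\in(0,\frac\pi2)$ satisfy $\sin^2r=k/n$. The points of $T_{k,l}$ are $p=(\cos r\,z,\sin r\,w)$ with $z\in\Sp^k$ and $w\in\Sp^l$. For the normal $N=(-\sin r\,z,\cos r\,w)$, the principal curvatures are
\begin{equation}\label{model}
\sqrt{k/l}\quad(k\text{ times}),\qquad -\sqrt{l/k}\quad(l\text{ times}).
\end{equation}
Hence $|\Ao|^2=n$, which gives the value of $\W(T_{k,l})$ stated above. Conversely, suppose that a closed connected hypersurface has constant principal curvatures equal to a positive multiple of (\ref{model}). Then it is a product of spheres, the multiple is $1$, and it is congruent to $T_{k,l}$; see \cite[Theorem 3.29]{CR}.

We normalize the energy density by
\[
E_k(A)=c_k|\Ao|^n,\qquad c_k=n^{-n/2}(k/l)^{(k-l)/2}.
\]
Since $c_k\W(T_{k,l})=|C_{k,l}|$, the inequality in Theorem \ref{main} reads
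\begin{equation}\label{goal}
\int_\Sigma E_k(A)\,d\Sigma\geq|C_{k,l}|.
\end{equation}

To compare the Clifford hypersurfaces we follow Stone \cite{St} and Viana \cite{V}. Put $\Lambda_x=|\Sp^x|(x/2\pi e)^{x/2}$, so that $|C_{k,l}|=|\Sp^n|\Lambda_k\Lambda_l/\Lambda_n$. We have
\[
(\log\Lambda_x)''=\frac1{2x}-\frac14\sum_{i\geq0}\Big(\frac{x+1}2+i\Big)^{-2}>0,
\]
and $\Lambda_x\to\sqrt2$ by Stirling's formula. Thus $\Lambda_x$ decreases from $\Lambda_1=\sqrt{2\pi/e}$ to $\sqrt2$. It follows that
\begin{equation}\label{areas}
|C_{k,l}|<2|\Sp^n|\qquad\text{and}\qquad\frac{\sigma_n}{|C_{k,l}|}\geq\frac{\sqrt2}{\Lambda_{\min(k,l)}}>0.93 .
\end{equation}

\section{Results}

\subsection{The energy density}
Let $A$ be a symmetric operator with eigenvalues $\lambda_1\geq\dots\geq\lambda_n$. Form $\bar A$ by replacing the first $k$ eigenvalues by their mean $\alpha$ and the last $l$ by their mean $\beta$. Define $\kappa\geq0$ and $s_*$ by
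\begin{equation}\label{kappa}
\alpha=s_*+\kappa\sqrt{k/l},\qquad\beta=s_*-\kappa\sqrt{l/k}.
\end{equation}
Then $\kappa=0$ only if $\Ao=0$, and
\begin{equation}\label{pyth}
|\Ao|^2=n\kappa^2+|A-\bar A|^2 .
\end{equation}

\begin{lemma}\label{algebra}
We have $D_k(A)\leq D_k(\bar A)=E_k(\bar A)\leq E_k(A)$. Moreover, $D_k(A)=E_k(A)$ only if $A=\bar A$.
\end{lemma}

\begin{proof}
For $\lambda_{k+1}\leq s\leq\lambda_k$, the inequality of the means in each block gives $|\det(A-s)|\leq(\alpha-s)^k(s-\beta)^l$. On $[\beta,\alpha]$ the right side has its unique maximum at $s_*$, with value $\kappa^n(k/l)^{(k-l)/2}=E_k(\bar A)$. Now use (\ref{pyth}).
\end{proof}

When the metric is multiplied by $e^{2u}$, the operator $A$ becomes $e^{-u}(A-\partial_Nu)$. Therefore the measures $D_k(A)\,d\Sigma$ and $E_k(A)\,d\Sigma$ are conformally invariant.

\subsection{Distance functions}
From now on $\Sigma$ is closed, connected and embedded, and $H_k(\Sigma)\neq0$. By the Mayer--Vietoris sequence, one of the two compact regions bounded by $\Sigma$ has $H_k\neq0$. We call it $\Omega$ and let $N$ be its outward normal. The map
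\[
P(p,t)=\cos t\,p+\sin t\,N(p),\qquad(p,t)\in\Sigma\times(0,\pi),
\]
has Jacobian $J=\sin^nt\,|\det(A-\cot t)|$, and so does $P(\cdot,t)$. For $1\leq j\leq n-1$ put
\[
I_j=\{t:\lambda_{j+1}<\cot t<\lambda_j\},\qquad J_j=J\,\mathbf 1_{I_j}.
\]
The functions $J_j$ are continuous in $(p,t)$, and
\begin{equation}\label{jac}
J_j\leq\sin^nt\;D_j(A).
\end{equation}

Call $x\in\Sp^{n+1}$ \textit{generic} if $\pm x\notin\Sigma$ and $\dist(x,\cdot)|_\Sigma$ is a Morse function with distinct critical values. The generic points form an open set of full measure. Indeed, nondegeneracy follows from Sard's theorem. The critical values are then locally smooth in $x$, and two of them have different gradients wherever they agree.

Let $x$ be generic and let $B(x,t)$ denote the open ball. At a critical point $p$ of $\dist(x,\cdot)|_\Sigma$ with value $t$, the ambient gradient points into $\Omega$ exactly when $P(p,t)=x$. In that case we call $(p,t)$ a \textit{critical pair} of $x$. The Hessian there is $\cot t-A$, so the index is $j$ when $t\in I_j$. We use Morse theory on manifolds with boundary \cite{La}. As $t$ increases, $\Omega\cap B(x,t)$ acquires, up to homotopy, one $j$-cell at each critical pair of index $j$. The only other cells are a $0$-cell if $x\in\Omega$ and an $(n+1)$-cell if $-x\in\Omega$.

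In particular, $x$ has at least $\dim H_k(\Omega)$ critical pairs of index $k$. Integrating over $x$ and using (\ref{jac}) gives the Chern--Lashof type bound
\begin{equation}\label{chern}
\int_\Sigma D_k(A)\,d\Sigma\geq|\Sp^n|\dim H_k(\Omega).
\end{equation}

\subsection{The selector}
Call an open ball $B$ \textit{essential} if the map $H_k(\Omega\cap B)\to H_k(\Omega)$ is nonzero. Every sufficiently small ball $D$ about a given point has two properties. It is not essential, because $\Omega\cap D$ lies in a contractible subset of $\Omega$. Its exterior is essential, because a $k$-cycle can be moved off a point. Thus
\[
f(x)=\inf\{t:B(x,t)\text{ is essential}\}
\]
takes values in $(0,\pi)$. By the triangle inequality, $f$ is $1$-Lipschitz.

Only a $k$-cell can enlarge the image in $H_k(\Omega)$. Hence a generic $x$ has a unique critical pair $(p,t)$ with $t=f(x)$, and this pair has index $k$. Near $x$ the function $f$ agrees with the corresponding smooth critical value, so
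\begin{equation}\label{grad}
\nabla f(x)=\partial_tP(p,t)=-\sin t\,p+\cos t\,N(p).
\end{equation}
In particular, every level set of $f$ has measure zero.

For $v$ in the open unit ball $B^{n+2}$ consider the conformal map
\[
G_v(x)=\frac{1-|v|^2}{|x+v|^2}(x+v)+v .
\]
Let $\Sigma_v=G_v(\Sigma)$, and let $f_v$ be the function $f$ associated with $G_v(\Omega)$. For $|v|=1$ set $f_v=\dist(v,\cdot)$.

\begin{lemma}\label{continuity}
The map $v\mapsto f_v$ is continuous from $\overline B{}^{n+2}$ to $C^0(\Sp^{n+1})$.
\end{lemma}

\begin{proof}
In the open ball, $|f_v-f_{v'}|\leq\sup\dist(G_v,G_{v'})$. Now let $v\to q\in\Sp^{n+1}$. Choose a ball $D$ about $-q$ with the two properties above. Given $\eta>0$, eventually $G_v$ maps the complement of $D$ into $B(q,\eta)$. If $t>\dist(q,x)+\eta$, then $G_v^{-1}B(x,t)$ contains the exterior of $D$ and is essential. If $t<\dist(q,x)-\eta$, then it lies in $D$ and is not essential. So $|f_v-f_q|\leq\eta$.
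\end{proof}

\subsection{Pairing of critical points}
The next lemma is used only in Section \ref{large}. We write $K_\pm=\max(\pm K,0)$.

\begin{lemma}\label{pairing}
Assume $2\leq k\leq n-2$ and $\dim H_k(\Omega)=1$. Let $K$ be continuous on $[0,\pi]$ with $K_-=K_L+K_R$, where $K_L\geq0$ is nonincreasing and $K_R\geq0$ is nondecreasing. Then $\int_{\Sp^{n+1}}K(f)$ is bounded above by each of
\[
\int_\Sigma\int J_kK_+\,dt\,d\Sigma
\]
and
\[
\int_\Sigma\bigg[\Big(\int J_kK\,dt\Big)_++\int\big(J_{k-1}K_L+J_{k+1}K_R\big)\,dt\bigg]d\Sigma .
\]
\end{lemma}

\begin{proof}
The first bound follows from the area formula. For the second, let $(p,t)$ be a critical pair of index $k$ of a generic point $x$, and let $Z=\Omega\cap B(x,t)$. Take a small $k$-disc $e\subset\Sigma$ centered at $p$ and tangent to the first $k$ principal directions. Then $e\setminus\{p\}\subset Z$, and $e$ represents the cell attached at $(p,t)$. Consider its class $[e]\in H_k(\Omega,Z)$. We say that the pair is of
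\begin{itemize}
\item type $-$ if $\partial[e]\neq0$ in $H_{k-1}(Z)$;
\item type $0$ if $\partial[e]=0$ and $[e]\neq0$;
\item type $+$ if $[e]=0$.
\end{itemize}
A pair of type $0$ enlarges the image in $H_k(\Omega)$. Since $\dim H_k(\Omega)=1$, this happens exactly when $t=f(x)$. A pair of type $-$ kills a $(k-1)$-class, and a pair of type $+$ creates a $k$-class that dies later.

By the normal form of a filtered complex over a field \cite{Ba}, the pairs of type $-$ are matched injectively with pairs of index $k-1$ and smaller $t$. Likewise, the pairs of type $+$ are matched injectively with pairs of index $k+1$ and larger $t$. Give a pair of index $k$ the weight $\omega=-K_L(t)$, $K(t)$ or $-K_R(t)$ according as its type is $-$, $0$ or $+$. The monotonicity of $K_L$ and $K_R$ yields
\[
K(f(x))\leq\sum_{\text{index }k}\omega+\sum_{\text{index }k-1}K_L(t)+\sum_{\text{index }k+1}K_R(t).
\]
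We integrate this over $x$. It remains to show that $\int J_k\,\omega\,dt\leq(\int J_kK\,dt)_+$ for almost every $p$.

For almost every $p$, the type is defined at almost every $t\in I_k$. The balls $B(P(p,t),t)$ increase with $t$, and one disc $e$ serves for any two values of $t$. Hence each of the conditions $\partial[e]=0$ and $[e]=0$ persists as $t$ increases. In other words, the types occur along $I_k$ in the order $-,0,+$.

Suppose that some $t_1$ of type $0$ has $K(t_1)>0$. For $t<t_1$ the type is $-$ or $0$ and $K_R(t)=0$, so $\omega\leq K$. The same holds for $t>t_1$ by symmetry. If there is no such $t_1$, then $\omega\leq0$ throughout. The claim follows in both cases.
\end{proof}

\section{Proof of Theorem \ref{general} and of Theorem \ref{main}(a)}

Let $\Phi$ be a map from $\mathbb{RP}^{n+3}$ to the space of mod $2$ $n$-cycles of $\Sp^{n+1}$, continuous in the flat topology. Suppose that some loop is mapped to the boundaries of a continuous path of sets joining $\emptyset$ to $\Sp^{n+1}$. Suppose also that $\Phi$ has no concentration of mass, which means that the mass of $\Phi$ in balls of radius $r$ tends to $0$ uniformly as $r\to0$. Then $\Phi$ is an $(n+3)$-sweepout in the sense of \cite{MN2}. By the definition of the width $\omega_{n+3}$, the supremum of its masses is at least $\omega_{n+3}(\Sp^{n+1})$.

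The value of this width is a consequence of the solution of the Solomon--Yau conjecture.

\begin{theorem}[\cite{OAI}; see {\cite[Theorem 1]{Che}}]\label{width}
For every $n\geq2$, $\omega_{n+3}(\Sp^{n+1})=\sigma_n$.
\end{theorem}

\noindent A family over $\mathbb{RP}^{n+3}$ is built in \cite{OAI} from the distance to a minimal cone, and its area bound uses minimality. Ours is built from the selector.

\begin{proof}[Proof of Theorem \ref{general}]
Let $\mathcal Q=\overline B{}^{n+2}\times[0,\pi]$ and $U_{v,t}=\{f_v<t\}$. By Lemma \ref{continuity}, and because level sets have measure zero, $U_{v,t}$ depends continuously on $(v,t)\in\mathcal Q$ in $L^1$. Let $\mu_{v,t}$ be its perimeter measure.

\smallskip
\noindent\textit{Step 1: interior parameters.} For $|v|<1$, $0<t<\pi$ and continuous $\chi\geq0$, we claim that
\begin{equation}\label{measure}
\int\chi\,d\mu_{v,t}\leq\int_{\Sigma_v}\chi(P(p,t))\,J_k(p,t)\,d\Sigma_v .
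\end{equation}
Call $t$ good if $\mathcal H^n$-almost every point of $\{f_v=t\}$ is generic. By the coarea formula almost every $t$ is good. For good $t$, (\ref{measure}) follows from the area formula for $P(\cdot,t)$. It extends to all $t$, since the left side is lower semicontinuous and the right side is continuous. By (\ref{jac}) and conformal invariance,
\begin{equation}\label{per}
\Per(U_{v,t})\leq\int_{\Sigma_v}J_k(p,t)\,d\Sigma_v\leq\sin^nt\int_\Sigma D_k(A)\,d\Sigma .
\end{equation}

\noindent\textit{Step 2: boundary parameters.} We claim that if $(v_i,t_i)\to(q,t)\in\partial\mathcal Q$, then
\begin{equation}\label{bdry}
\limsup_i\Per(U_{v_i,t_i})\leq|\Sp^n|\sin^nt .
\end{equation}
We may assume that the $(v_i,t_i)$ are interior. If $t\in\{0,\pi\}$ the claim follows from (\ref{per}), so let $|q|=1$ and $0<t<\pi$. By lower semicontinuity we may move the $t_i$ slightly and assume that they are good.

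Given $\varepsilon>0$, choose a ball $D$ about $-q$ with $\int_{\Sigma\cap D}D_k(A)<\varepsilon$. The points of $\{f_{v_i}=t_i\}$ whose selected critical point $p$ lies in $G_{v_i}(D)$ have total area less than $\varepsilon$. For the other points, $p\to q$ uniformly. Let $V=-\nabla\langle\cdot,q\rangle$. By (\ref{grad}), $\langle V,\nabla f_{v_i}\rangle\to\sin t$ uniformly at those points. Since $|V|\leq1$, the divergence theorem gives
\[
\sin t\,\Per(U_{v_i,t_i})\leq\int_{U_{v_i,t_i}}\operatorname{div}V+2\varepsilon+o(1).
\]
The integral tends to $\int_{B(q,t)}\operatorname{div}V=|\Sp^n|\sin^{n+1}t$. This proves (\ref{bdry}).

\smallskip
\noindent\textit{Step 3: the sweepout.} If mass concentrated, then a weak limit of the measures $\mu_{v_i,t_i}$ along convergent parameters would have an atom. At an interior parameter, (\ref{measure}) bounds such a limit by the push-forward of $J_k\,d\Sigma_v$ under $P(\cdot,t)$. This has no atoms, by the area formula. At a boundary parameter, (\ref{bdry}) and lower semicontinuity show that the limit is zero or the area measure of a round sphere. So there is no concentration of mass.

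For $(v,t)\in\partial\mathcal Q$, the sets $U_{v,t}$ and $U_{-v,\pi-t}$ are complementary up to measure zero. Hence $(v,t)\mapsto\partial U_{v,t}$ descends to the quotient of $\mathcal Q$ by the antipodal map of its boundary, which is $\mathbb{RP}^{n+3}$. Along the loop $t\mapsto(0,t)$ the sets go from $\emptyset$ to $\Sp^{n+1}$. By Theorem \ref{width} and (\ref{per}),
\begin{equation}\label{chain}
\sigma_n\leq\sup_{\mathcal Q}\Per(U_{v,t})\leq\int_\Sigma D_k(A)\,d\Sigma .
\end{equation}
The last assertion of the theorem follows from Lemma \ref{algebra} and (\ref{areas}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Here $|C_{k,l}|=\sigma_n$, so (\ref{goal}) follows from (\ref{chain}) and Lemma \ref{algebra}.

Suppose that equality holds. Then $A=\bar A$ everywhere, and both inequalities in (\ref{chain}) are equalities. Take parameters with $\Per(U_{v_i,t_i})\to\sigma_n$. Since $\sigma_n>|\Sp^n|$, (\ref{bdry}) shows that they subconverge to an interior point $(v,t)$. By (\ref{per}), $t=\pi/2$ and $J_k(\cdot,\pi/2)=D_k(A)$ on $\Sigma_v$. We replace $\Sigma$ by $\Sigma_v$. At every non-umbilic point we now have $s_*=0$, so the principal curvatures are $\kappa$ times those in (\ref{model}). Let $O$ be a component of the non-umbilic set. By Section \ref{tori}, it suffices to show that $O=\Sigma$ and that $\kappa$ is constant.

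If $n\geq4$, both principal curvatures are multiple. By the Codazzi equation, each is constant along its own eigendistribution. Thus $\kappa$ is constant on $O$. It follows that $O$ is closed and equals $\Sigma$.

If $n=3$, the Gauss map $N:O\to\Sp^4$ is an immersion with the reciprocal principal curvatures. These have the form $\nu,\nu,-2\nu$, where $|\nu|=1/(\sqrt2\kappa)$. For such minimal hypersurfaces Otsuki \cite{O1} showed that $|\nabla\varrho|^2+\varrho^2+\varrho^{-4}$ is constant, where $\varrho=|\nu|^{-1/3}$. Hence $\kappa$ is bounded away from zero on $O$, and again $O=\Sigma$. The minimal immersion $N$ has area $\int_\Sigma|\det A|=\sigma_3<2|\Sp^3|$, so it is an embedding by the monotonicity formula. A closed embedded minimal hypersurface with two distinct principal curvatures is a Clifford hypersurface \cite{O1,O2}. Therefore $\kappa$ is constant.
\end{proof}

\section{Proof of Theorem \ref{main}(b)}\label{large}

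In this section $2/3\leq k/l\leq3/2$. All limits are taken as $n\to\infty$, uniformly in $k$, and $C$ denotes constants independent of $n$ and $k$. We use the variable
\[
\tau=\tau(t)=\sqrt{2n}\,(t-\pi/2),\qquad\text{so that}\quad\sin^nt\leq e^{-\tau^2/4},
\]
and we extend each $J_j$ by zero to $\tau\in\R$. Integrals without a domain are taken over $\R$.

\subsection{The test function}
Let $r$ be as in Section \ref{tori}. Put $y(\zeta)=\sin^2(r+\zeta/\sqrt{2n})$ while the argument of the sine lies in $[0,\frac\pi2]$. Extend $y$ by $0$ on the left and by $1$ on the right. Define
\[
F=y-\frac{k+1}{n+2},\qquad K=c_*+\frac{n^2}{4kl}\Big(2n\,F'^2-2(n+2)F^2\Big),
\]
where the constant $c_*$ will be chosen in Lemma \ref{critical}. Note that $2nF'^2=4y(1-y)$. By Taylor expansion, $K(\zeta)-c_*\to1-\zeta^2$ locally uniformly. Also $|K-c_*|\leq C(1+\zeta^2)$.

We first study $K$ against operators with two eigenvalues. Given $\bar A$ as in (\ref{kappa}) with $\kappa>0$, put $a=1/\kappa$ and $b=-\sqrt{2n}\,s_*/\kappa$. The quotient $J_k/E_k$ for $\bar A$ is
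\[
\gamma_n(\tau)=\cos^n\Big(\frac{\tau}{\sqrt{2n}}\Big)\,\psi_n\Big(a\sqrt{2n}\tan\frac\tau{\sqrt{2n}}-b\Big),
\]
where
\[
\psi_n(\xi)=\Big(1+\sqrt{\frac l{2nk}}\,\xi\Big)_+^k\Big(1-\sqrt{\frac k{2nl}}\,\xi\Big)_+^l .
\]
The function $\psi_n$ is unimodal with maximum $1$, and it converges to $e^{-\xi^2/4}$ smoothly on compact sets. It stays uniformly bounded if each exponent is lowered by at most $2$. Its derivative is $-\xi/2$ times the same product with exponents $k-1$ and $l-1$.

Consequently, for $(a,b)$ near $(1,0)$, the derivatives of $\gamma_n$ in $(a,b,\tau)$ of order at most two are bounded by $C(1+\tau^4)e^{-\tau^2/8}$. They converge to those of
\[
\gamma(\tau)=\exp\Big(-\frac{\tau^2}4-\frac{(a\tau-b)^2}4\Big).
\]
Define
\[
M_n(a,b,d)=\int\gamma_n(\zeta+d)K(\zeta)\,d\zeta,\qquad M(a,b,d)=\int\gamma(\zeta+d)(3-\zeta^2)\,d\zeta .
\]
With $u^2=2/(1+a^2)$ and $\bar\tau=ab/(1+a^2)$, a Gaussian integration gives
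\begin{equation}\label{M}
M=\sqrt{2\pi}\;e^{-b^2/(4+4a^2)}\;u\,\big(3-u^2-(\bar\tau-d)^2\big).
\end{equation}
The Willmore torus corresponds to $(a,b)=(1,0)$. We put $m_n=M_n(1,0,0)$ and $m=M(1,0,0)=2\sqrt{2\pi}$.

\begin{lemma}\label{critical}
For large $n$ we can choose $c_*$ so that $(1,0,0)$ is a critical point of $M_n$. Then $c_*\to2$, $M_n\to M$ in $C^2$ near $(1,0,0)$, and
\begin{equation}\label{normal}
m_n|C_{k,l}|=c_*\sqrt{2n}\,|\Sp^{n+1}| .
\end{equation}
\end{lemma}

\begin{proof}
On $T_{k,l}\times I_k$ we have $P(p,t)=(-\sin\varphi\,z,\cos\varphi\,w)$, where $\varphi=r+\tau/\sqrt{2n}$ ranges over $(0,\frac\pi2)$. This parametrizes $\Sp^{n+1}$ up to a null set. In these coordinates $F(\tau)$ is a spherical harmonic of degree two, with eigenvalue $2(n+2)$ and with $|\nabla F|^2=2nF'^2$. So $K(\tau)$ has mean $c_*$ on the sphere, which is (\ref{normal}). Testing the eigenvalue equation against $F'(\tau)$ shows that $K'(\tau)$ has mean zero. Hence $\partial_dM_n(1,0,0)=0$.

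Next write the eigenvalues (\ref{model}) as $\cot\vartheta_i$. Consider the curve of parameters given by the eigenvalues $\cot(\vartheta_i+h)$ and by $d=\sqrt{2n}\,h$. Along this curve, $\gamma_n(\cdot+d)$ is a multiple of its value at $h=0$, and so $M_n=m_n\max\gamma_n$. Since $\max\gamma_n\leq1$ with equality at $h=0$, the derivative of $M_n$ along the curve vanishes there. The derivative of $b$ along it is nonzero. It therefore remains only to arrange that $\partial_aM_n(1,0,0)=0$.

This is a linear equation for $c_*$. Its coefficients converge to those of the equation $\partial_a\big(c_*u+u-u^3\big)=0$ at $u=1$, whose unique solution is $c_*=2$. The $C^2$ convergence follows by dominated convergence.
\end{proof}

Now $K(\zeta)\to3-\zeta^2$. Since $K$ is a concave quadratic in the monotone function $y$ and $K(0)>0$, the function $K_L=K_-\mathbf 1_{\zeta<0}$ is nonincreasing and $K_R=K_-\mathbf 1_{\zeta>0}$ is nondecreasing.

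\begin{lemma}\label{balance}
There are $v\in B^{n+2}$ and $d\in\R$ such that
\[
\int_{\Sp^{n+1}}K(\tau(f_v)-d)\geq c_*|\Sp^{n+1}| .
\]
\end{lemma}

\begin{proof}
Let $q=F(\tau(f_v)-d)$. By Lemma \ref{continuity}, the vector field
\[
(v,d)\longmapsto-\Big(\int_{\Sp^{n+1}}q\,x,\ \int_{\Sp^{n+1}}q\Big)
\]
is continuous on $\overline B{}^{n+2}\times[-T,T]$. For large $T$, the function $q$ is a negative constant when $d=T$ and a positive constant when $d=-T$. When $|v|=1$, it is a nondecreasing function of $\dist(v,\cdot)$. In that case either $q$ is a nonzero constant or $-\int q\,x$ is a positive multiple of $v$. So on the boundary the field points weakly outward and does not vanish. By Brouwer's theorem it has an interior zero.

At this zero, $q$ is orthogonal to the harmonics of degrees $0$ and $1$. Hence $\int|\nabla q|^2\geq2(n+2)\int q^2$. Since $f_v$ is $1$-Lipschitz, $|\nabla q|^2\leq2nF'^2$, and the lemma follows.
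\end{proof}

\subsection{A pointwise inequality}
We interpolate between the two bounds of Lemma \ref{pairing} with the weight $\theta=\theta(d)=(1-\frac45d^2)_+$. For a symmetric operator $A$ and $d\in\R$ put
\[
\mathcal G(A,d)=(1-\theta)\int J_kK_++\theta\Big(\int J_kK\Big)_++\theta\int\big(J_{k-1}K_L+J_{k+1}K_R\big).
\]
Here the integrals are taken in $\tau$, and $K$, $K_L$, $K_R$ are evaluated at $\tau-d$. Besides $M$, the limit of $\mathcal G$ involves the two functions
\[
Q(d)=\int(3-\zeta^2)_+\,e^{-(\zeta+d)^2/4}d\zeta,\qquad R(d)=\int_{\sqrt3}^\infty(\zeta^2-3)\,e^{-(\zeta-d)^2/4}d\zeta .
\]

\begin{lemma}\label{gauss}
For all $a\geq0$ and $b,d\in\R$:
\begin{enumerate}
\item $Q(d)\leq1.209\,m\,e^{-7d^2/40}$;
\item $\Psi:=\theta M_++(1-\theta)Q\leq m\,e^{-0.007d^2}$, and $\Psi=m$ only at $(1,0,0)$;
\item $2.28\,\theta(d)R(|d|)<m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The probability density proportional to $(3-\zeta^2)_+$ has even moments $3^{j+1}/((2j+1)(2j+3))$. From $e^{-x}\leq1-x+x^2/2$ we get
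\[
Q(0)\leq4\sqrt3\Big(1-\frac3{20}+\frac{27}{1120}\Big)<1.209\,m .
\]
A comparison of power series shows that the mean of $\cosh(d\zeta/2)$ for this density is at most $e^{3d^2/40}$. Now
\[
Q(d)=e^{-d^2/4}\int(3-\zeta^2)_+\,e^{-\zeta^2/4}\cosh(d\zeta/2)\,d\zeta .
\]
The last two factors are monotone in $|\zeta|$ in opposite directions, so Chebyshev's integral inequality gives (1).

(2) Apply $1-x\leq e^{-x}$ to the last factor of (\ref{M}). Since $\bar\tau^2=2(2-u^2)\,b^2/(4+4a^2)$, the Cauchy--Schwarz inequality yields
\[
M\leq m\,\frac{u(3-u^2)}2\,\exp\Big(-\frac{d^2}{7-3u^2}\Big).
\]
If $u^2\geq3/7$, the right side is at most $me^{-7d^2/40}$. If $u^2<3/7$, it is at most $0.85\,me^{-d^2/7}$, which is smaller than $me^{-7d^2/40}$ when $d^2\leq5/4$. For $d^2\geq5/4$ we have $\theta=0$. Using (1) and $1-\theta\leq\frac45d^2$, we find
\[
\Psi\leq m\,(1+0.168\,d^2)\,e^{-0.175d^2}\leq m\,e^{-0.007d^2}.
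\]
If $\Psi=m$, then $d=0$ and $M=m$. By (\ref{M}) this forces $u=1$ and $b=0$.

(3) The function $R$ is log-concave, being a convolution of log-concave functions. With $h=\sqrt3-1$, integration by parts gives
\[
R(1)=(2h+4)e^{-h^2/4},\qquad R'(1)=4e^{-h^2/4}+2\int_h^\infty e^{-x^2/4}dx .
\]
The last integral lies between $\sqrt\pi-h$ and $\sqrt\pi$. Hence $R(1)<4.78$ and $1.15<R'(1)/R(1)<1.5$. For $0\leq d\leq1$ it follows that
\[
\theta R\leq4.78\,\big(1-\tfrac45d^2\big)\,e^{-1.15(1-d)}<2.17 ;
\]
the middle expression is largest at the positive root of $0.92d^2+1.6d=1.15$. For $1\leq d\leq\sqrt5/2$ we have $\theta R\leq0.2\cdot4.78\,e^{0.18}<2$. Finally, $2.28\cdot2.17<5<m$.
\end{proof}

\begin{lemma}\label{pointwise}
If $n$ is large, then $\mathcal G(A,d)\leq m_nE_k(A)$ for all $A$ and $d$. Equality is possible only if $\Ao=0$ or $A$ has the eigenvalues (\ref{model}).
\end{lemma}

\begin{proof}
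Both sides vanish when $\Ao=0$. Suppose that along a sequence $n\to\infty$ we are given $k$, $A$ and $d$ with
\begin{equation}\label{contra}
\mathcal G(A,d)\geq m_nE_k(A)>0 .
\end{equation}
It suffices to show that, along a subsequence, (\ref{contra}) is an equality and $A$ has the eigenvalues (\ref{model}). We pass to subsequences without further comment.

Put $g_j=J_j/E_k(A)$. The derivative of $\log c_k$ in $k$ has absolute value at most $\log\frac32+\frac5{12}<\log2.28$ in our range. By (\ref{jac}) and Lemma \ref{algebra}, for large $n$,
\begin{equation}\label{envelope}
g_k\leq e^{-\tau^2/4},\qquad g_{k\pm1}\leq2.28\,e^{-\tau^2/4}.
\end{equation}
If $d^2\geq5/4$, then $\mathcal G/E_k(A)\leq Q(d)+o(1)$ uniformly in $d$. This contradicts Lemma \ref{gauss}(2). So we may assume that $d$ converges.

\smallskip
\noindent\textit{Step 1: at most one of the integrals $\int g_j$, $|j-k|\leq1$, has a positive limit.} Suppose that two of them do, with indices $j$ and $j'$. By (\ref{envelope}) there are bounded sequences $\tau$ and $\tau'$ at which $g_j$ and $g_{j'}$, respectively, stay bounded away from zero. Let $s$ and $s'$ be the corresponding values of $\cot t$. Some eigenvalue lies between them, and $|s-s'|\leq C/\sqrt n$. Applying Lemma \ref{algebra} to the other $n-1$ eigenvalues gives
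\[
|\det(A-s)|\leq|s-s'|\cdot C\sqrt n\,c_k|\Ao|^{n-1}\leq C\,E_k(A)/|\Ao| .
\]
Hence $|\Ao|$ is bounded.

Every $s\in(\lambda_{j+1},\lambda_j)$ has at least $n/3$ eigenvalues on each side, so $\sum(\lambda_i-s)^2\leq4|\Ao|^2$. On this interval, therefore,
\[
\frac{d^2}{ds^2}\log|\det(A-s)|=-\sum_i(\lambda_i-s)^{-2}\leq-\frac{n^2}{4|\Ao|^2}.
\]
It follows that the integral of $|\det(A-s)|$ over the interval is at most $CD_j(A)/n$. Thus $\int g_j\leq C/\sqrt n$, a contradiction.

If $\int g_k\to0$, then Step 1 and (\ref{envelope}) give $\mathcal G/E_k(A)\leq2.28\,\theta R(|d|)+o(1)$. This contradicts Lemma \ref{gauss}(3). Therefore $\int g_k$ has a positive limit, and $\int g_{k\pm1}\to0$.

\smallskip
\noindent\textit{Step 2: $A$ approaches the model.} Let $a$, $b$ and $\gamma_n$ be associated with $\bar A$, and put
\[
\bar E=E_k(\bar A),\qquad X=|A-\bar A|^2/\kappa^2 .
\]
By (\ref{pyth}),
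\begin{equation}\label{penalty}
E_k(A)=\bar E\,(1+X/n)^{n/2}\geq\bar E\,(1+X/2).
\end{equation}
For $s=\cot t\in(\beta,\alpha)$ we can write $J_k=\bar E\gamma_n\prod(1+x_i)_+$. Here $x_i=(\lambda_i-\alpha)/(\alpha-s)$ for $i\leq k$, and $x_i=(\beta-\lambda_i)/(s-\beta)$ for $i>k$. Note that $\sum x_i=0$. If $\sum x_i^2<1$, then
\[
\prod(1+x_i)=\prod(1+x_i)e^{-x_i}\geq\prod(1-x_i^2)\geq1-\sum x_i^2 .
\]
With $\delta=\min(\alpha-s,s-\beta)/\kappa$, we conclude that
\begin{equation}\label{shape}
\gamma_n\big(1-\min(1,X/\delta^2)\big)\leq J_k/\bar E\leq\gamma_n .
\end{equation}

If $(a,b)$ tended to infinity, then $\gamma_n\to0$ almost everywhere and $\int g_k\to0$. So $(a,b)$ converges, $\gamma_n\to\gamma$, and $\liminf\delta^2\geq2/3$ at each $\tau$. Let $Y=\lim\min(1,3X/2)$. By (\ref{shape}) and $\gamma\leq e^{-\tau^2/4}$,
\[
\limsup\frac1{\bar E}\int J_kK_+\leq Q,\qquad\limsup\frac1{\bar E}\int J_kK\leq(1-Y)M+YQ .
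\]
Combining this with (\ref{contra}), (\ref{penalty}) and Lemma \ref{gauss}, we obtain
\[
m\,(1+Y/3)\leq(1-Y)\Psi+YQ\leq m\,(1+0.21\,Y).
\]
Hence $Y=0$ and $\Psi=m$. In other words, $X\to0$ and $(a,b,d)\to(1,0,0)$.

\smallskip
\noindent\textit{Step 3: the exact comparison.} On $(\lambda_{k+2},\lambda_{k+1})$, the last $l$ factors of $\det(A-s)$ have absolute value at most $2\kappa\sqrt X$, and the others at most $C\kappa$. The same holds on $(\lambda_k,\lambda_{k-1})$ with the first $k$ factors. Since $\bar E\geq\kappa^n$,
\[
J_{k\pm1}/\bar E\leq C^nX^{n/5}e^{-\tau^2/4}\leq o(1)\,X\,e^{-\tau^2/4}.
\]

Next, $\gamma_n/\delta^2\leq Ce^{-\tau^2/4}$, by the remark on lowering the exponents of $\psi_n$. At $(1,0,0)$ we have $\int\gamma\,(3-\tau^2)_-\leq Q(0)-m\leq0.21\,m$. So (\ref{shape}) gives, for large $n$,
\[
\frac1{\bar E}\int J_kK\leq M_n+X\int\gamma_nK_-\delta^{-2}\leq M_n+\frac{m_nX}3 .
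\]
Also $\int J_kK_+\leq1.21\,m_n\bar E$ by Lemma \ref{gauss}(1). Altogether,
\begin{equation}\label{local}
\mathcal G/\bar E\leq\Psi_n+0.4\,m_nX,\qquad\Psi_n:=\theta M_n+1.21(1-\theta)m_n .
\end{equation}

By Lemma \ref{critical}, $\Psi_n$ has a critical point at $(1,0,0)$ with value $m_n$, and it converges in $C^2$ near that point. By (\ref{M}), the limit equals
\[
m\Big(1-\tfrac32(u-1)^2-\tfrac14(b-d)^2-0.082\,d^2\Big)
\]
up to terms of third order. Its Hessian is negative definite. Hence, on a neighborhood independent of $n$, we have $\Psi_n\leq m_n$ with equality only at $(1,0,0)$. Now (\ref{contra}), (\ref{penalty}) and (\ref{local}) force $X=0$ and $(a,b,d)=(1,0,0)$ for large $n$, and they force equality in (\ref{contra}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
If $\dim H_k(\Omega)\geq2$, then (\ref{goal}) holds strictly, by (\ref{chern}), (\ref{areas}) and Lemma \ref{algebra}. So assume that $\dim H_k(\Omega)=1$. Take $v$ and $d$ from Lemma \ref{balance}, and replace $\Sigma$ by $\Sigma_v$. By (\ref{normal}) and Lemmas \ref{balance}, \ref{pairing} and \ref{pointwise},
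\begin{align*}
m_n|C_{k,l}|&\leq\sqrt{2n}\int_{\Sp^{n+1}}K(\tau(f)-d)\\
&\leq\int_\Sigma\mathcal G(A,d)\,d\Sigma\leq m_n\int_\Sigma E_k(A)\,d\Sigma .
\end{align*}
Since $m_n>0$ for large $n$, this is (\ref{goal}).

If equality holds, then every point of $\Sigma$ is either umbilic or has the principal curvatures (\ref{model}). Since $\Sigma$ is connected and is not a sphere, the second alternative holds everywhere. Thus $\Sigma$ is congruent to $T_{k,l}$.
\end{proof}

\end{document}
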